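\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\SSS}{\mathbb S}
\newcommand{\BO}[1]{\mathrm{BO}\langle #1\rangle}
\newcommand{\MO}[1]{\mathrm{MO}\langle #1\rangle}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\conn}{\operatorname{conn}}

\title{Morava K-theory of connective covers\\ and the connectivity of null-bordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stolz, and later Burklund, Hahn and Senger, obstructed an exotic sphere of dimension $k$ from bounding a manifold whose connectivity is a definite fraction of $k$. We show that for periodic families of chromatic height at least two, a much smaller connectivity is already impossible. At every prime, an element of the $k$-stem which acts nontrivially on a fixed telescope of such a height is nonzero in $\MO n$-bordism once $n>Ck^{1-\delta}$, where $C,\delta>0$ depend only on the finite spectrum defining the telescope. At odd primes, for elements detected by Morava K-theory localization, $n>C(k^2\log k)^{1/3}$ suffices. This applies to the spheres $\beta_t$ with $p\geq5$ and $p\nmid t$, and also excludes them from the inertia groups of closed manifolds of that connectivity. The proofs bound the $v_h$-torsion of the connective covers of $\mathrm{BO}$ in a range of degrees which grows faster than their connectivity.
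\end{abstract}

\tableofcontents

\section{Introduction}

Exotic spheres and connective covers are linked by bordism. A highly connected manifold has a stable normal bundle which lifts far up the Whitehead tower of the orthogonal group, while a homotopy sphere has a framing, which lifts it all the way. How highly connected can a manifold with a given exotic boundary be? This question goes back to Wall's classification of highly connected manifolds \cite{Wall}. Here we study it for the spheres which come in chromatic periodic families.

\medskip
Write $\BO n$ for the $(n-1)$-connected cover of $\mathrm{BO}$ and $\MO n$ for its Thom spectrum. These form a tower under the sphere spectrum,
\[
\SSS\longrightarrow\cdots\longrightarrow\MO9\longrightarrow\MO8=\mathrm{MString}\longrightarrow\mathrm{MSpin}\longrightarrow\mathrm{MSO}\longrightarrow\mathrm{MO}\;.
\]
Fix a prime $p$, at which all spectra will be localized. For $k\geq2$ and $0\neq x\in\pi_k\SSS$, put
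\[
\conn(x)=\max\{\,n\;:\;x\text{ maps to zero in }\pi_k\MO n\,\}\;.
\]
The quotient $\MO n/\SSS$ has no cells below dimension $n$, so $\conn(x)\leq k+1$. Equality holds on the image of $J$. Thus at chromatic height one this invariant can grow as fast as the dimension.

\medskip
Away from the image of $J$, the first general results are those of Stolz \cite{Stolz}, who treated manifolds of connectivity about $k/2$. Burklund, Hahn and Senger extended these in \cite{BHS1}. In \cite{BHS2} they proved that, for any $\theta>5/12$ and all large $k$, a homotopy sphere in the inertia group of a $\lfloor\theta k\rfloor$-connected closed $k$-manifold bounds a parallelizable manifold. These theorems apply to all homotopy spheres, and they assume connectivity linear in $k$. Their method is to show that an element which dies in $\MO n$ has large Adams filtration. A periodic family has Adams filtration growing linearly with its dimension, so a comparison of this kind leaves open whether $\conn(x)$ grows linearly along it.

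\medskip
We show that it does not, as soon as the height is at least two and the elements are detected on a fixed finite spectrum.

\begin{theorem}[Power saving at all primes and heights]\label{thmA}
Let $V$ be a finite spectrum of type $h\geq2$ with a $v_h$-self map $\phi$. There are constants $C,\delta>0$ such that, if $x\in\pi_k\SSS$ satisfies $\phi^e\circ(x\wedge V)\neq0$ for all $e\geq0$, then
\[
\conn(x)\leq C\,k^{1-\delta}\;.
\]
\end{theorem}

At odd primes, computations in Morava K-theory give an exponent which depends on neither the prime nor the height.

\begin{theorem}[An explicit exponent]\label{thmB}
Let $p$ be odd and let $V$ be a finite spectrum of type $h\geq2$. There is a constant $C$ such that, if $x\in\pi_k\SSS$ acts nontrivially on $L_{K(h)}V$, then
\[
\conn(x)\leq C\,(k^2\log k)^{1/3}\;.
\]
\end{theorem}

Every $K(h)$-locally nonzero member of a $v_h$-periodic family lies in an arithmetic subfamily which satisfies these detection hypotheses for a single $V$ (Lemma \ref{family}). The basic example is Smith's family $\beta_t\in\pi_{2(p^2-1)t-2p}\,\SSS$, for $p\geq5$ \cite{Smith}.

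\begin{corollary}[The spheres of the $\beta$-family]\label{corC}
For each $p\geq5$ there is a constant $C$ with the following property. Let $p\nmid t$, let $\Sigma$ be a homotopy $k$-sphere with a framing whose class has $p$-component $\beta_t$, and let $n>C(k^2\log k)^{1/3}$.

\noindent{\bf (i)} $\Sigma$ bounds no compact smooth $(n-1)$-connected manifold.

\noindent{\bf (ii)} If $M$ is a closed oriented smooth $(n-1)$-connected $k$-manifold, there is no orientation-preserving diffeomorphism $M\#\Sigma\cong M$.
\end{corollary}

Two effects govern these results. The first is \emph{acyclicity}. By Ravenel and Wilson \cite{RW2}, the space $K(\pi,j)$ is $K(h)$-acyclic for $j\geq h+2$, so the tower above is eventually constant after $K(h)$-localization; see \cite{RWY}\cite{KLW} for the Morava K-theory of the covers. For $p\geq5$, string bordism has no $p$-torsion \cite{HR}, and hence $\beta_t$ vanishes in $L_{K(2)}\MO n$ for every $n$. The localization which detects $\beta_t$ in the sphere therefore cannot detect it in any of these bordism theories.

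\medskip
The second effect is \emph{delay}. Although $\BO n$ has a great deal of periodic homology, at heights $h\geq2$ none of it comes from low-dimensional cells. In a range of degrees extending to a power of $n$ greater than one, every class is killed by a comparatively small power of $v_h$. A null-bordism of $x$ gives a class in $\MO n/\SSS$, and if that class falls in this range then $x$ is $v_h$-torsion too.

\medskip
The filtrations used for Theorem \ref{thmA}, the bar filtration and the Goodwillie tower of $\Sigma^\infty\Omega^\infty$, are those applied to $\MO n$ in low degrees in \cite{BHS1}. Our addition is a polynomial estimate valid for all of their layers. Theorem \ref{thmB} rests on the Hopf ring of Ravenel and Wilson \cite{RW1}, and the use of torsion-free infinite loop spaces to resolve others is in the spirit of \cite{RWY}. We prove upper bounds only, and do not determine the exact order of growth of $\conn(\beta_t)$.

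\medskip
Section \ref{sec2} collects the background, on periodic families in Section \ref{sec21}, on Thom spectra and extended powers in Section \ref{sec22}, and on the Hopf ring in Section \ref{sec23}. The computations are in Section \ref{sec3}. We prove Theorem \ref{thmA} in Section \ref{sec31}, bound the torsion in the connective Morava K-homology of $\BO n$ in Section \ref{sec32}, and deduce Theorem \ref{thmB} in Section \ref{sec33}. The application to exotic spheres is in Section \ref{sec34}.

\section{Periodicity, Thom spectra, and the Hopf ring}\label{sec2}

\subsection{Periodic families}\label{sec21}

A finite spectrum $V$ has type $h$ if $h$ is the least integer with $K(h)_*V\neq0$. We write $DV$ for its dual and $\End V=V\wedge DV$. We use the following results of Hopkins and Smith \cite{HoS}.

\begin{theorem}[Nilpotence and periodicity]\label{periodicity}
\noindent{\bf (i)} An element in the homotopy of a ring spectrum is nilpotent if its Hurewicz image in $K(i)$-homology is nilpotent for all $0\leq i\leq\infty$.

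\noindent{\bf (ii)} A finite spectrum of type $h\geq1$ has a $v_h$-self map $\phi:\Sigma^dV\to V$, with $d>0$, which is invertible on $K(h)_*V$ and nilpotent on $K(i)_*V$ for $i\neq h$. Any two such maps have a common power.
\end{theorem}

We also need two facts about $K(h)$-localization, for which see \cite[Sections 7 and 8]{HS}. The second comes from the Hopkins--Ravenel smash product theorem.

\begin{theorem}[Finite spectra in the $K(h)$-local category]\label{local}
\noindent{\bf (i)} $L_{K(h)}\SSS$ is the homotopy limit of a tower of spectra $L_{K(h)}V_i$, where the $V_i$ have type $h$. Each homotopy group of $L_{K(h)}V_i$ is finite.

\noindent{\bf (ii)} If $V$ has type $h$, then $L_{K(h)}V$ is a retract of a spectrum with a finite filtration whose layers are $K(h)$-modules.
\end{theorem}

\begin{lemma}[Detection along a periodic family]\label{family}
Let $Z$ have type $h$, with $v_h$-self map $u$, and let $x_t=g\circ u^t\circ f$ for maps $f:\SSS\to Z$ and $g:Z\to\SSS$ of any degrees. Suppose $x_{t_0}$ is nonzero in $\pi_*L_{K(h)}\SSS$. Then there are a type $h$ spectrum $V$ and an integer $N>0$ such that $x_{t_0+Nj}$ acts nontrivially on $L_{K(h)}V$ for all $j\geq0$.
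\end{lemma}

\begin{proof}
By Theorem \ref{local}(i) there is no $\lim^1$ term, so $x_{t_0}$ has nonzero image in some $L_{K(h)}V_i$. It therefore acts nontrivially on that spectrum. Take $V=V_i$, with self map $\phi$. Both $u\wedge V$ and $Z\wedge\phi$ are $v_h$-self maps of $Z\wedge V$, so $u^N\wedge V=Z\wedge\phi^M$ for some $N,M>0$. Hence $x_{t_0+Nj}\wedge V=\phi^{Mj}\circ(x_{t_0}\wedge V)$, and $\phi$ is a $K(h)$-equivalence.
\end{proof}

For the same reason, the detection hypothesis of Theorem \ref{thmB} implies that of Theorem \ref{thmA}.

\subsection{Thom spectra and extended powers}\label{sec22}

A spectrum is \emph{$N$-connective} if its homotopy vanishes below degree $N$. For $n\geq3$ put
\[
Y_n=\Sigma^{-1}\tau_{\geq n}ko\;,\qquad G_n=\Omega^\infty Y_n=\Omega\BO n\;.
\]
Then $Y_n$ is an $(n-1)$-connective $ko$-module. The Thom spectrum $\MO n$ is the homotopy orbit spectrum for the action of $G_n$ on $\SSS$ through the $J$-homomorphism \cite{ABGHR}. The bar construction thus gives $\MO n/\SSS$ an exhaustive increasing filtration with layers
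\begin{equation}\label{bar}
\Sigma^i(\Sigma^\infty G_n)^{\wedge i}\;,\qquad i\geq1\;.
\end{equation}
The $i$th layer is $in$-connective. To analyze it we use the following (see \cite{AK}).

\begin{theorem}[The Goodwillie tower of $\Sigma^\infty\Omega^\infty$]\label{goodwillie}
Let $Y$ be $N$-connective, $N\geq1$. For each $m\geq1$ there is a map $\Sigma^\infty\Omega^\infty Y\to P_m(Y)$ with $(m+1)N$-connective fiber, where $P_m(Y)$ has a finite filtration with layers $D_jY=(Y^{\wedge j})_{h\Sigma_j}$, $1\leq j\leq m$.
\end{theorem}

Write $N(Y)$ for $Y^{\wedge p}$ with the cyclic action of $C_p$. Any other spectrum is given the trivial action.

\begin{lemma}[Comparison with the norm]\label{thick}
If $U$ is a finite spectrum, then $U$ and $N(U)$ generate the same thick tensor ideal of spectra with $C_p$-action.
\end{lemma}

\begin{proof}
By Balmer and Sanders \cite{BS}, following Strickland, the thick tensor ideal generated by a finite genuine $C_p$-spectrum is determined by the types of its underlying spectrum and of its geometric fixed points. For the inflation of $U$ these are both $U$. For the norm of $U$ they are $U^{\wedge p}$ and $U$ \cite{HHR}. So the two generate the same ideal. Now apply the exact symmetric monoidal functor from genuine $C_p$-spectra to spectra with $C_p$-action.
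\end{proof}

\subsection{The Hopf ring with coefficients in connective Morava K-theory}\label{sec23}

Let $p$ be odd and $h\geq2$. We write $k(h)_*=\F_p[v]$, where $|v|=2p^h-2$. The formal group law of $k(h)$ is $p$-typical, with $p$-series $vx^{p^h}$. To keep the two sets of generators apart, write $BP_*=\mathbb Z_{(p)}[w_1,w_2,\dots]$, and let $F$ be the formal group law of $BP$.

The groups $k(h)_t(\Omega^\infty\Sigma^{a}BP)$ carry two gradings. We call $t$ the \emph{degree} and $a$ the \emph{index}. The next statement is obtained by passing to indecomposables in the Ravenel--Wilson presentation of the Hopf ring.

\begin{theorem}[{\cite{Wilson}\cite{RW1}}]\label{hopf}
For even $a>0$, the algebra $k(h)_*(\Omega^\infty\Sigma^aBP)$ is polynomial over $\F_p[v]$ on generators of even degree. Its module of indecomposables is the index $a$ part of the ring
\[
Q=\big(\F_p[v]\otimes BP_*\big)[b_1,b_2,\dots]\big/\big(b(x+_{k(h)}y)=b(x)+_Fb(y)\big)\;,\qquad b(x)=\textstyle\sum b_ix^i\;.
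\]
Here $b_i$ has degree $2i$ and index $2$, and $v$ has index $0$. An element of $BP_{j}$ has degree $0$ and index $-j$, and acts through the corresponding self map of $BP$.
\end{theorem}

We need $Q$ as a complete intersection. For ordinary homology such a description appears in \cite{RW1}. Let $P=\F_p[v,w_1,w_2,\dots,c_0,c_1,\dots]$, where $c_i$ has degree $2p^i$ and index $2$. Put $c(x)=\sum^F c_ix^{p^i}$, and define $r_j\in P$, of degree $2p^j$ and index $2$, by the equation of $p$-typical curves
\begin{equation}\label{rj}
[p]_F\big(c(x)\big)-_Fc\big(vx^{p^h}\big)={\sum_{j\geq1}}^{F}\,r_j\,x^{p^j}\;.
\end{equation}

\begin{lemma}[Presentation of the indecomposables]\label{presentation}
We have $Q\cong P/(r_1,r_2,\dots)$, and the sequence $r_1,r_2,\dots$ is regular.
\end{lemma}

\begin{proof}
By Cartier theory \cite{Haz}, a homomorphism from the formal group law of $k(h)$ to $F$ is the same as a $p$-typical curve $c$ in $F$ satisfying $\mathbf Fc=\mathbf V^{h-1}[v]c$. The operator $\mathbf V$ is injective, and $\mathbf{VF}=p$ over $\F_p$-algebras. So this equation is equivalent to the vanishing of \eqref{rj}, which gives the presentation.

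Modulo $v$, the elements $r_1,\dots,r_N$ involve only $w_1,\dots,w_N$ and $c_0,\dots,c_{N-1}$. At a point over a field where $w_a$ and $c_b$ are the first nonzero coordinates of each kind, the series $[p]_F(c(x))$ has leading term $w_ac_b^{p^a}x^{p^{a+b}}$. Hence the zero locus of $r_1,\dots,r_N$ is a union of coordinate subspaces of codimension $N$. The grading by $2\cdot\mathrm{degree}-\mathrm{index}$ is positive on every variable, so $v,r_1,\dots,r_N$ is a homogeneous regular sequence, in any order.
\end{proof}

Put $w=w_1$ and $\bar P=P/(w_2,w_3,\dots)=\F_p[v,w,c_0,c_1,\dots]$. Define
\begin{equation}\label{rbar}
\bar r_j=w\,c_{j-1}^p-v^{p^{j-h}}c_{j-h}\;,\qquad j\geq1\;,
\end{equation}
where the second term is omitted for $j<h$. Let $\mathcal K=\bar P\otimes\Lambda[\rho_1,\rho_2,\dots]$ be the Koszul complex with $d\rho_j=\bar r_j$. The generator $\rho_j$ has degree $2p^j$ and index $2$.

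\begin{corollary}[A Koszul complex for $BP\langle1\rangle$]\label{koszul}
There is an isomorphism of bigraded $\F_p[v]$-modules
\[
\operatorname{Tor}_s^{BP_*}\big(Q,BP\langle1\rangle_*\big)\cong H_s(\mathcal K)\;.
\]
\end{corollary}

\begin{proof}
The sequence $w_2,w_3,\dots$ is regular on $P$. By Lemma \ref{presentation}, the left side is therefore the Koszul homology of $\bar P$ with respect to the $r_j$. Over $\bar P$ we have $[p]_F(y)=wy^p$, so the left side of \eqref{rj} becomes
\[
{\sum_{j\geq1}}^F\,wc_{j-1}^p\,x^{p^j}\;-_F\;{\sum_{j\geq h}}^F\,v^{p^{j-h}}c_{j-h}\,x^{p^j}\;.
\]
It follows that $r_j\equiv\bar r_j$ modulo $(\bar r_1,\dots,\bar r_{j-1})$. A unitriangular change of generators does not alter a Koszul complex.
\end{proof}

\section{Computations for the connective covers of $\mathrm{BO}$}\label{sec3}

\subsection{Torsion exponents of extended powers and of $\MO n$}\label{sec31}

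In this section $p$ is any prime, $V$ has type $h\geq2$, and $\phi:\Sigma^dV\to V$ is a $v_h$-self map with cofiber $W$.

\begin{definition}
A spectrum $Y$ has \emph{exponent at most $e$} if $\phi^e\wedge Y$ is null. For a spectrum with $C_p$-action, we require it to be null in the category of spectra with $C_p$-action.
\end{definition}

A bound on the exponent passes to retracts, wedges, smash products with any object, and homotopy orbits. Bounds add in cofiber sequences. Moreover,
\begin{equation}\label{cancel}
\text{if }V\wedge Y\text{ has exponent at most }e\text{, then so does }Y\;.
\end{equation}
Indeed, the coevaluation $V\to(V\wedge DV)\wedge V$ is split injective, and it intertwines $\phi^e$ with $V\wedge DV\wedge\phi^e$.

The spectra $W$ and $ko$ have finite exponent. To see this, apply Theorem \ref{periodicity}(i) to the image of $\phi$ in the rings $\End V\wedge\End W$ and $\End V\wedge ko$, both of which are $K(h)$-acyclic. For $ko$ this uses $h\geq2$. Let $e_1\geq1$ bound the exponent of $ko$. A $ko$-module $Y$ is a retract of $ko\wedge Y$, so $e_1$ bounds the exponent of $Y_n$ for every $n$.

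\begin{proposition}[Polynomial growth of exponents]\label{growth}
There is a constant $\gamma\geq0$, depending only on $V$ and $\phi$, such that if $Y$ has exponent at most $e\geq1$ then $D_jY$ has exponent at most $j^\gamma e$, for all $j\geq1$.
\end{proposition}

\begin{proof}
By Lemma \ref{thick}, $N(W)$ is in the thick ideal generated by $W$, so it has exponent at most some $e_0\geq1$. By the same lemma, $V$ is a retract of an object with a finite filtration whose layers have the form $N(V)\wedge Z$. Let $l$ be the number of these layers.

The cofiber $V/\phi^e$ has a filtration with the $e$ layers $\Sigma^{id}W$, $0\leq i<e$. Its $p$th smash power inherits a $C_p$-equivariant filtration with at most $pe$ layers, whose sum is
\[
N\Big(\bigvee_{0\leq i<e}\Sigma^{id}W\Big)\simeq N(W)\wedge N\Big(\bigvee_{0\leq i<e}S^{id}\Big)\;.
\]
So $N(V/\phi^e)$ has exponent at most $pe_0e$.

Since $\phi^e\wedge Y$ is null, $V\wedge Y$ is a retract of $(V/\phi^e)\wedge Y$. Thus $N(V)\wedge N(Y)$ is a retract of $N(V/\phi^e)\wedge N(Y)$, and it too has exponent at most $pe_0e$. Consequently $V\wedge N(Y)$ has exponent at most $\lambda e$, where $\lambda=lpe_0$. By \eqref{cancel} the same holds for $N(Y)$, and hence for $(Y^{\wedge p})_{hC_p}$.

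By the transfer, $D_jY$ is a retract of the homotopy orbits of $Y^{\wedge j}$ under a Sylow $p$-subgroup of $\Sigma_j$. That spectrum is a smash product of factors, each obtained from $Y$ by applying $(-)^{\wedge p}_{hC_p}$ at most $\log_pj$ times. So we may take $\gamma=\log_p\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $n=\conn(x)$. We may assume $3\leq n\leq k+1$. For a spectrum $Z$ put $T_i(Z)=\pi_i(\End V\wedge Z)$, on which $\phi$ acts by composition, raising degrees by $d$. Choose $b\geq0$ so that $\End V$ is $(-b)$-connective, and put
\[
D=2k+2\;,\qquad m=\Big\lfloor\frac{D+b}{n-1}\Big\rfloor\geq1\;,\qquad e=\lfloor e_1m^{\gamma+1}\rfloor\;.
\]
By Theorem \ref{goodwillie} and Proposition \ref{growth}, $P_m(Y_n)$ has exponent at most $e$. Since $(m+1)(n-1)>D+b$, the map
\[
T_i(\Sigma^\infty G_n\wedge Z)\longrightarrow T_i(P_m(Y_n)\wedge Z)
\]
is injective for $i\leq D$ and $Z$ connective. Each layer \eqref{bar} has the form $\Sigma^\infty G_n\wedge Z$. So $\phi^e$ annihilates $T_i$ of every layer whenever $i+de\leq D$.

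As $x$ dies in $\MO n$, it is the boundary of some $y\in\pi_{k+1}(\MO n/\SSS)$. By connectivity, $y$ comes from the $m$th stage of the bar filtration. Suppose that $k+1+dme\leq D$. Then each of $m$ successive multiplications by $\phi^e$ lowers the filtration of $\mathrm{id}_V\wedge y\in T_{k+1}(\MO n/\SSS)$, so $\phi^{me}$ kills this class. Taking boundaries gives $\phi^{me}\circ(x\wedge V)=0$, contrary to hypothesis. Therefore
\[
k+1<dme\leq de_1\Big(\frac{2k+2+b}{n-1}\Big)^{\gamma+2}\;.
\]
Solving for $n$ gives the theorem with $\delta=1/(\gamma+2)$.
\end{proof}

\subsection{Connective Morava K-homology of $\BO n$}\label{sec32}

From now on $p$ is odd. The main result of this section is the following.

\begin{theorem}[Torsion in the Morava K-homology of $\BO n$]\label{torsion}
Let $h\geq2$ and $n\leq D<n^2/(32p)$. Put
\[
m=D/n\;,\qquad L=1+\lfloor\log_pD\rfloor\;,\qquad e=\lfloor16p\,L\,m^3\rfloor\;.
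\]
Then $v^e$ annihilates $\widetilde{k(h)}_i(\BO n)$ whenever $i+e|v|\leq D$.
\end{theorem}

We first estimate the derived indecomposables, and then pass to the whole algebra.

\begin{lemma}[Torsion in the Koszul complex]\label{linear}
Let $0\neq z\in H_s(\mathcal K)$ have index at least $n$ and degree $t<n^2/(32p)$. Then $t\geq n$, $s\leq\log_pt$, and $v^\epsilon z=0$ for some integer $\epsilon\leq8p\,(t/n)^2$.
\end{lemma}

\begin{proof}
Each generator of $\mathcal K$ has degree at least its index, so $t\geq n$. A product of $s$ distinct $\rho_j$ has degree at least $p^s$, so $s\leq\log_pt$.

Consider the ring $\bar Q=\bar P/(\bar r_1,\bar r_2,\dots)$. We claim that in it
\begin{equation}\label{wtorsion}
w^{1+p+\dots+p^i}\,c_i^{p^{i+1}}=0\qquad\text{for all }i\geq0\;.
\end{equation}
For $i\leq h-2$, which includes $i=0$, we have $wc_i^p=0$ by \eqref{rbar}. For larger $i$, the element $(wc_i^p)^{p^i}$ is a multiple of $c_{i'}^{p^i}$, where $i'=i+1-h<i$. By induction this is killed by $w^{1+p+\dots+p^{i-1}}$, which proves the claim. On the other hand, $v^{p^i}c_i=wc_{i+h-1}^p$ is a multiple of $w$. Raising this to the power $p^{i+1}$ and using \eqref{wtorsion}, we find
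\begin{equation}\label{vtorsion}
v^{p^{2i+1}}y_i=0\quad\text{in }\bar Q\;,\qquad\text{where }y_i=c_i^{2p^{i+1}}\;.
\end{equation}

Let $\mathcal K_i$ be the Koszul complex of $\bar P$ with respect to all the $\bar r_j$ together with $y_0,\dots,y_i$, and let $\mathcal K_{-1}=\mathcal K$. Let $q=p^{I+1}$ be the least power of $p$ with $q\geq2t/n$. Then $I\geq0$ and $q<2pt/n$. The $y_i$ form a regular sequence, so $\mathcal K_I$ is quasi-isomorphic to $\mathcal K/(y_0,\dots,y_I)$.

Count the letters $c_i$ and $\rho_i$ in a nonzero monomial of degree $t$ in this quotient. At most $\sum_{i\leq I}2p^{i+1}\leq4q$ of them have $i\leq I$. The others have degree at least $2q$, so there are at most $t/(2q)$ of them. Each letter has index $2$, while $v$ and $w$ have index at most $0$. The index of the monomial is thus at most
\[
8q+\frac tq<\frac{16pt}{n}+\frac n2<n\;.
\]
It follows that $z$ maps to zero in $H_*(\mathcal K_I)$.

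Each $H_*(\mathcal K_{i-1})$ is a $\bar Q$-module, and the kernel of its map to $H_*(\mathcal K_i)$ consists of the multiples of $y_i$. By \eqref{vtorsion}, this kernel is killed by $v^{p^{2i+1}}$. Descending from $i=I$ to $i=0$, we get $v^\epsilon z=0$ with
\[
\epsilon=\sum_{i=0}^Ip^{2i+1}\leq\frac{2q^2}p\leq8p\,(t/n)^2\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
\emph{Step 1: a resolution.} At an odd prime, the Adams splitting identifies $\tau_{\geq n}ko$ with a finite wedge $X$ of spectra $\Sigma^aBP\langle1\rangle$, with $a\geq n$ even (see \cite{JW}). Regard $X$ as a $BP$-module. Choose a simplicial resolution $X_\bullet\to X$ by free $BP$-modules on generators of even dimensions at least $n$, so that $\pi_*X_\bullet$ is a free resolution of $\pi_*X$ \cite[Section 7.2.1]{Lurie}. The functor $\Omega^\infty$ commutes with geometric realizations of connective spectra \cite[Section 1.4.3]{Lurie}.

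Let $A_\bullet=k(h)_*(\Omega^\infty X_\bullet)$, with augmentation ideal $J_\bullet$. The simplicial filtration gives a first quadrant spectral sequence of $\F_p[v]$-modules
\begin{equation}\label{ss}
E^2_{s,t}=(\pi_sJ_\bullet)_t\;\Longrightarrow\;\widetilde{k(h)}_{s+t}(\BO n)\;.
\end{equation}
By Theorem \ref{hopf} each $A_s$ is polynomial, so
\[
J_\bullet^j/J_\bullet^{j+1}\cong\Sym^j(M_\bullet)\;,\qquad M_\bullet=J_\bullet/J_\bullet^2\;,
\]
with symmetric powers taken over $\F_p[v]$. The ideal $J_\bullet$ lies in degrees at least $n$. Hence $J_\bullet^j$ vanishes in degrees at most $D$ when $j>m$.

\medskip
\emph{Step 2: the indecomposables.} The simplicial operators of $X_\bullet$ are matrices over $BP_*$, and they act on indecomposables by the same matrices. By Theorem \ref{hopf} and Corollary \ref{koszul}, $\pi_sM_\bullet$ is the sum, over the wedge summands $\Sigma^aBP\langle1\rangle$ of $X$, of the index $a$ part of $H_s(\mathcal K)$. This is a bounded below graded $\F_p[v]$-module of finite type, so it is a direct sum of cyclic modules.

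Now $M_\bullet$ is levelwise free over a graded principal ideal domain. By the Dold--Kan correspondence it is simplicially homotopy equivalent to a sum $\bigoplus_\alpha M_\alpha$, where $M_\alpha$ corresponds to the minimal free resolution of one cyclic summand. Say this summand is generated in simplicial dimension $s_\alpha$ and degree $t_\alpha$. If $t_\alpha\leq D$, then Lemma \ref{linear} shows that the normalized complex of $M_\alpha$ is a shift of
\[
\F_p[v]\xrightarrow{\;v^{\epsilon_\alpha}\;}\F_p[v]\;,\qquad\epsilon_\alpha\leq8p\,(t_\alpha/n)^2\;,
\]
placed in dimensions $s_\alpha+1$ and $s_\alpha$, with $s_\alpha+1\leq L$.

\medskip
\emph{Step 3: symmetric powers.} A functor applied levelwise preserves simplicial homotopies. So $\Sym^j(M_\bullet)$ is homotopy equivalent to a sum of terms
\[
\bigotimes_\alpha\Sym^{a_\alpha}(M_\alpha)\;,\qquad\sum_\alpha a_\alpha=j\;.
\]
Such a term vanishes in degrees at most $D$ unless $\sum a_\alpha t_\alpha\leq D$. In that case its homotopy lies in dimensions at most $jL$, by the Dold--Puppe bound: a polynomial functor of degree $j$ takes a complex concentrated in dimensions at most $L$ to one concentrated in dimensions at most $jL$ \cite{DP}.

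Moreover, some $\alpha$ with $a_\alpha>0$ has $t_\alpha\leq D/j$. Multiplication by $v^{\epsilon_\alpha}$ on this $M_\alpha$ is null-homotopic. Applying $\Sym^{a_\alpha}$, multiplication by $v^{a_\alpha\epsilon_\alpha}$ is null-homotopic on that factor, and so on the whole term. We have
\[
a_\alpha\epsilon_\alpha\leq j\cdot8p\,(m/j)^2=8p\,m^2/j\;.
\]
Thus, in degrees at most $D$, the group $\pi_s\Sym^j(M_\bullet)$ vanishes for $s>jL$ and is killed by $v^{f_j}$, where $f_j=\lfloor8pm^2/j\rfloor$.

\medskip
\emph{Step 4: extensions.} Let $g_s$ be the sum of the $f_j$ over those $1\leq j\leq m$ with $jL\geq s$. Apply Step 3 successively to the long exact sequences of the pairs $J_\bullet^{j+1}\subset J_\bullet^j$. This shows that $v^{g_s}$ kills $E^2_{s,t}$ in \eqref{ss}, and hence $E^\infty_{s,t}$, whenever $t+g_s|v|\leq D$. Finally,
\[
\sum_{s\geq0}g_s=\sum_{1\leq j\leq m}(jL+1)f_j\leq\sum_{1\leq j\leq m}2jL\cdot\frac{8pm^2}j\leq16p\,L\,m^3\;.
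\]
So the left side is at most $e$. Given a class of degree $i$ with $i+e|v|\leq D$, multiply it by $v^{g_s}$ for decreasing values of $s$. All degrees remain at most $D$, and the $s$th multiplication moves the class into filtration less than $s$. After $s=0$ the class is zero.
\end{proof}

\subsection{Survival in $\MO n$-bordism}\label{sec33}

We now convert the torsion bound into a statement about skeleta.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $R=L_{K(h)}\End V$. The hypothesis says that the composite $S^k\xrightarrow{x}\SSS\to R$ is nonzero. By Theorem \ref{local}(ii), $R$ is a retract of a spectrum filtered by finitely many $K(h)$-modules, say $l$ of them. A map which is zero on $K(h)$-homology is zero on cohomology with coefficients in any $K(h)$-module. By induction on the layers, a composite of $l$ such maps is zero on $R$-cohomology.

Let $n=\conn(x)$, and suppose that $n>C(k^2\log k)^{1/3}$. Since $n\leq k+1$, by enlarging $C$ we may assume $k\geq2l$. Take $D=2k$ and let $e$ be as in Theorem \ref{torsion}. Then $e$ is at most a constant times $k^3\log k/n^3$, hence at most a constant times $k/C^3$. For $C$ large in terms of $p$, $h$ and $l$, we therefore have
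\[
n\leq D<\frac{n^2}{32p}\qquad\text{and}\qquad l\,(e|v|+1)\leq k\;.
\]

Let $Z$ be the fiber of $\SSS\to\MO n$, with skeleta $Z^{(a)}$. Oriented bundles are $k(h)$-orientable at odd primes, so the Thom isomorphism gives
\[
k(h)_i(Z)\cong\widetilde{k(h)}_{i+1}(\BO n)
\]
as $\F_p[v]$-modules. Put $a_r=k+r(e|v|+1)$ for $0\leq r\leq l$, so that $a_l\leq D$. We claim that $Z^{(a_r)}\to Z^{(a_{r+1})}$ is zero on $K(h)$-homology for $r<l$.

The quotient $k(h)_*(Z^{(a_r)})/v$ embeds in $H_*(Z^{(a_r)};\F_p)$. Hence $k(h)_*(Z^{(a_r)})$ is generated in degrees at most $a_r$. By Theorem \ref{torsion}, $v^e$ times each generator vanishes in $k(h)_*(Z)$. This product has degree less than $a_{r+1}$, so it already vanishes in $k(h)_*(Z^{(a_{r+1})})$. Inverting $v$ proves the claim.

As $x$ dies in $\MO n$, it lifts to $Z$, and so to $Z^{(a_0)}$. Its image in $R$ is then the composite
\[
S^k\longrightarrow Z^{(a_0)}\longrightarrow Z^{(a_1)}\longrightarrow\cdots\longrightarrow Z^{(a_l)}\longrightarrow\SSS\longrightarrow R\;,
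\]
which is null by the first paragraph. This is a contradiction.
\end{proof}

\subsection{The $\beta$-family and exotic spheres}\label{sec34}

Let $p\geq5$ and $V(1)=\SSS/(p,v_1)$. The following is a standard calculation, which we recall.

\begin{lemma}[Detection of $\beta_t$]\label{beta}
If $p\nmid t$, then $\beta_t$ has nonzero image in $\pi_*L_{K(2)}V(1)$.
\end{lemma}

\begin{proof}
By sparseness, a class of filtration two in the Adams--Novikov spectral sequence of $L_{K(2)}V(1)$ is not hit by a differential. So it suffices to work in the $E_2$-term, which after setting $v_2=1$ is the cohomology of the Morava stabilizer algebra $S(2)$. Modulo $(p,v_1)$, the element $\beta_t$ is represented by
\[
\pm\binom t2v_2^{t-2}k_0\;\pm\;t\,v_2^{t-1}b_0\;,\qquad k_0=2t_2\otimes t_1^p+t_1\otimes t_1^{2p}\;,\qquad b_0=\sum_{0<i<p}\frac1p\binom pi\,t_1^i\otimes t_1^{p-i}\;;
\]
see \cite{OS}. By \cite[Section 6.3]{Ravenel}, $H^*(S(2))$ is computed by the exterior complex on $h_{1,0},h_{1,1},h_{2,0},h_{2,1}$, where $h_{i,j}$ corresponds to $t_i^{p^j}$. The four products $h_{1,i}h_{2,j}$ give a basis of $H^2$. In this basis $k_0$ is $2h_{2,0}h_{1,1}$, and the coproduct of $t_3^p$ shows that $b_0$ is $\pm(h_{1,1}h_{2,0}+h_{2,1}h_{1,1})$. These two classes are linearly independent, and the coefficient $t$ is nonzero modulo $p$.
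\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By Lemma \ref{beta}, Theorem \ref{thmB} applies with $V=V(1)$. So $\beta_t$ is nonzero in $\pi_k\MO n$ for $n$ in the stated range, and we may take $n\geq2$.

The $\BO n$-structures on the oriented manifold $\Sigma$ form a torsor under a quotient of $\pi_k\mathrm O$, so each comes from a framing. Changing the framing changes the framed bordism class by an element of the image of $J$ \cite{KM}. This has no $p$-component, because $k$ is even and $p$ is odd. Thus $\Sigma$ is nonzero in $\MO n$-bordism with every such structure.

By obstruction theory, an oriented $(n-1)$-connected manifold has a unique $\BO n$-structure. An $(n-1)$-connected manifold with boundary $\Sigma$ would give a null-bordism, which proves (i). A diffeomorphism as in (ii) would preserve these unique structures. It would give $[M]+[\Sigma]=[M\#\Sigma]=[M]$, and so $[\Sigma]=0$, which proves (ii).
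\end{proof}

\begin{remark}[The hypotheses]
The theorems fail at height one. At an odd prime the elements $\alpha_t$ with $p\nmid t$ act nontrivially on $L_{K(1)}(\SSS/p)$, but they lie in the image of $J$ and so have $\conn=k+1$. At higher heights our constants depend on $V$. We obtain no uniform bound for elements, such as $\beta_{p^a}$, which are not shown to be detected on a single finite spectrum.
\end{remark}

Lemma \ref{linear} gives a torsion bound quadratic in $t/n$, while Theorem \ref{torsion} gives a cubic one. The extra factor comes from allowing every possible extension in Step 4. If it can be removed, the exponent $2/3$ in Theorem \ref{thmB} becomes $1/2$. It would be interesting to know whether $\conn(\beta_t)$ has order $\sqrt t$ for $p\nmid t$. A lower bound of this kind would require constructing null-bordisms, which our methods do not do.

\end{document}
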